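\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.65cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,cite,hyperref}

\allowdisplaybreaks
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em,itemsep=0.25em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\KK}{\mathbf K}
\newcommand{\eps}{\varepsilon}
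\newcommand{\dd}{\,\mathrm d}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}

\title[Filtration laws at finite pore Reynolds number]
{Filtration Laws at Finite Pore Reynolds Number: Homogenization for Arbitrary Forces and Failure of the Navier--Stokes Cell Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We homogenize the stationary Navier--Stokes equations in a periodic porous medium in dimension $N\in\{2,3\}$ at the critical scaling, where the pore Reynolds number is of order one. The limit was known only for small forces. For every force $f\in L^2$ we prove that all limits obey a local law $U\in\KK(f-\nabla p_0)$, with $p_0\in W^{1,1}$. The convex sets $\KK(\zeta)$ are defined by lattice-invariant statistical solutions. They reduce to the flux of the Navier--Stokes cell problem of Sanchez-Palencia and Lions wherever the cell flow is energy stable. We then show that this cell problem does not give the limit in general. For every $L_0$ there is a three-dimensional medium and a constant force for which the cell problem has exactly one solution, even on all supercells of side at most $L_0$, and defines a strongly monotone permeability, while exact microscopic solutions converge to a different filtration velocity. The proofs use a sublinear drag bound, a local energy identity which is borderline in dimension three, and a degree argument that embeds the Kolmogorov instability in an array of spheroids.
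\end{abstract}

\maketitle

\section{Introduction}

Darcy's law describes flow through a porous medium as long as inertia is negligible in the pores. When it is not, the standard procedure is to solve the Navier--Stokes equations on one period cell and to take the mean velocity as the filtration law. This paper derives a law that holds for forces of any size. It shows that the one-cell procedure is correct up to the threshold of energy stability, and that it can be wrong beyond it.

\subsection{Model and motivation}

Let $N\in\{2,3\}$ and $Y=(-\frac12,\frac12)^N$.

\begin{assumption}\label{ass:geometry}
The solid $T\Subset Y$ is a nonempty open set with smooth boundary, possibly with several components, and $Y^*:=Y\setminus\overline T$ is connected. The set $\Omega\subset\R^N$ is a bounded connected Lipschitz domain.
\end{assumption}

Put $\F:=\R^N\setminus(\overline T+\Z^N)$ and $\Omega_\eps:=\Omega\cap\eps\F$. We study
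\begin{equation}\label{Peps}
\left\{
\begin{aligned}
-\eps^2\Delta u_\eps+\eps\diver(u_\eps\otimes u_\eps)+\nabla p_\eps&=f_\eps&&\text{in }\Omega_\eps,\\
\diver u_\eps&=0&&\text{in }\Omega,\\
u_\eps&=0&&\text{in }\Omega\setminus\Omega_\eps .
\end{aligned}
\right.
\end{equation}
Our conventions are $(a\otimes b)_{ij}=a_ib_j$ and $(\nabla v)_{ij}=\partial_jv_i$, and the divergence of a matrix acts on its rows. In \eqref{Peps}, viscosity, inertia and the force have the same order inside a pore.

A two-scale expansion leads to the \emph{Navier--Stokes system with two pressures} of Sanchez-Palencia \cite{SP} and Lions \cite{Lions}. It consists of the cell problem
\begin{equation}\label{cell}
-\Delta w+w\cdot\nabla w+\nabla q=\zeta\ \text{ in }\F,\qquad \diver w=0,\qquad w=0\ \text{ in }T+\Z^N,
\end{equation}
with $\zeta\in\R^N$ and $(w,q)$ periodic under $\Z^N$, together with the macroscopic relations
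\begin{equation}\label{twopressure}
\zeta=f-\nabla p_0,\qquad U=\int_Yw\dd y,\qquad \diver U=0 .
\end{equation}
Problem \eqref{cell} always has a solution, and its solutions are smooth in $\overline\F$. When the velocity is unique, we denote it by $w_\zeta$ and set $\K(\zeta):=\int_Yw_\zeta\dd y$.

We address two questions. What law do the limits of \eqref{Peps} obey when the force is not small? Is it the law \eqref{cell}--\eqref{twopressure}?

\subsection{Literature review}

For vanishing pore Reynolds number, Darcy's law was established in \cite{Tartar,Allaire89,Mikelic91}, and weak inertial corrections are studied in \cite{BMM,BMW}. Douanla, Fotso Tachago and Woukeng \cite{DFW} recently treated stresses of Orlicz growth with nonlinear wall slip. Their convective term carries a factor $\eps^\kappa$ and disappears in the limit for $\kappa>\kappa_c$, where $\kappa_c=1$ for a Newtonian fluid. They leave the critical exponent open and expect an inertial cell problem there. That question is our starting point, and we take it up for Newtonian flow without slip.

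For this flow, Mikeli\'c \cite{Mikelic95} and Maru\v si\'c-Paloka--Mikeli\'c \cite{MM} justified \eqref{cell}--\eqref{twopressure} for small forces; the latter paper also gives an error estimate. We know of no earlier result for large forces. The recent work on vanishing viscosity in perforated domains \cite{Hofer,HHR}, including the measure-valued limits of \cite{HHR}, requires a small particle Reynolds number. The complementary regime is listed as open in \cite{Hofer}.

Computations of Agnaou, Lasseux and Ahmadi \cite{ALA} show that the onset of unsteady flow in a periodic array depends on the number of cells used. In nonconvex elasticity, M\"uller \cite{Muller} proved that one cell does not suffice to compute the homogenized energy. Theorem~B below is a counterpart of his example for steady viscous flow, where there is no minimization principle to produce the competing solution.

\subsection{Hypotheses and the statistical cell problem}

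A \emph{weak solution} of \eqref{Peps} is a distributional solution with $u_\eps\in H^1(\Omega)^N$ and $p_\eps\in L^2_{\rm loc}(\Omega_\eps)$. No condition is imposed on $\partial\Omega$.

\begin{assumption}\label{ass:energy}
The parameter $\eps$ runs through a sequence tending to zero, $f_\eps\to f$ in $L^2(\Omega)^N$, and $(u_\eps,p_\eps)$ are weak solutions with
\[
\sup_\eps\int_\Omega\big(|u_\eps|^2+\eps^2|\nabla u_\eps|^2\big)\dd x<\infty .
\]
\end{assumption}

A \emph{Dirichlet solution} is a weak solution in the $H^1$-closure of the solenoidal fields of $C_c^\infty(\Omega_\eps)^N$. Such solutions exist for every force \cite{Galdi}, and they satisfy
\begin{equation}\label{energy}
\eps^2\int_\Omega|\nabla u_\eps|^2\dd x=\int_\Omega f_\eps\cdot u_\eps\dd x .
\end{equation}
Poincar\'e's inequality in each cell then gives the bound in Assumption~\ref{ass:energy}. The same is true under periodic conditions on $\partial\Omega$.

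Call a field \emph{admissible} if it lies in $H^1_{\rm loc}(\R^N)^N$, is solenoidal and vanishes in $T+\Z^N$. Let $\mathcal S$ be the set of admissible $u$ which solve $-\Delta u+u\cdot\nabla u+\nabla P=0$ in $\F$ for some $P$. It is a Borel subset of the Polish space $\mathcal X:=L^4_{\rm loc}(\R^N)^N$. Solutions of \eqref{cell} belong to $\mathcal S$, with $P=q-\zeta\cdot y$.

Fix solenoidal fields $\phi^\xi\in C_c^\infty(Y)^N$, linear in $\xi\in\R^N$ and equal to $\xi$ near $\overline T$; they are constructed in Lemma~\ref{lem:drag}. The flux, the dissipation and the drag on $T$ are given by
\[
J(u):=\int_Yu\dd y,\qquad D(u):=\int_Y|\nabla u|^2\dd y,\qquad
F(u)\cdot\xi:=\int_Y\big(u\otimes u:\nabla\phi^\xi+u\cdot\Delta\phi^\xi\big)\dd y .
\]

\begin{definition}\label{def:stat}
A \emph{statistical cell solution} with driving force $\zeta\in\R^N$ is a probability measure $\PP$ on $\mathcal S$ which is invariant under translations by $\Z^N$ and whose expectation $\E$ satisfies
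\[
\E D<\infty,\qquad \E F=\zeta,\qquad \E D\le\zeta\cdot\E J .
\]
We write $\KK(\zeta)$ for the set of the mean fluxes $\E J$ of these measures.
\end{definition}

The next notion is the classical energy criterion of hydrodynamic stability \cite{Serrin}.

\begin{definition}\label{def:stable}
A solution $w$ of \eqref{cell} is \emph{energy stable} if there is $\gamma>0$ such that
\[
\int_{\R^N}\big(|\nabla v|^2+v\otimes v:\nabla w\big)\dd y\ge\gamma\int_{\R^N}|\nabla v|^2\dd y
\]
for all admissible $v$ with compact support. We write $\mathcal Z$ for the set of $\zeta$ admitting such a solution.
\end{definition}

\subsection{Main results}

The first theorem gives a limit law with no restriction on the size of the force.

\begin{theoremA}
Let Assumptions~\ref{ass:geometry} and~\ref{ass:energy} hold. After extraction, and after adding constants to $p_\eps$, there are $U\in L^2(\Omega)^N$, $p_0\in W^{1,1}(\Omega)$ and a finite measure $\mu$ on $\Omega$ such that
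\[
u_\eps\wto U\ \text{ in }L^2(\Omega)^N,\qquad
\mathbf 1_{\Omega_\eps}(p_\eps-p_0)\to0\ \text{ in }L^1_{\rm loc}(\Omega),\qquad
\eps^2|\nabla u_\eps|^2\dd x\overset{*}{\wto}\mu,
\]
and $u_\eps$ has a weak two-scale limit $u_0$. Moreover:
\begin{enumerate}
\item We have $\diver U=0$ and, almost everywhere in $\Omega$,
\begin{equation}\label{law}
U\in\KK(f-\nabla p_0),\qquad \frac{\mathrm d\mu}{\mathrm dx}=(f-\nabla p_0)\cdot U .
\end{equation}
\item Each $\KK(\zeta)$ is nonempty, compact and convex, and the graph of $\KK$ is closed. There is $C=C(T)$ such that
\[
|V|^2+|\zeta|\log(1+|\zeta|)\le C\,\zeta\cdot V\qquad\text{for all }V\in\KK(\zeta).
\]
\item The set $\mathcal Z$ contains a neighbourhood of $0$. For $\zeta\in\mathcal Z$, problem \eqref{cell} has a unique solution, and $\delta_{w_\zeta}$ is the only statistical cell solution; thus $\KK(\zeta)=\{\K(\zeta)\}$. At almost every $x$ with $f(x)-\nabla p_0(x)\in\mathcal Z$, we have $u_0(x,\cdot)=w_{f(x)-\nabla p_0(x)}$.
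\item Let the $u_\eps$ be Dirichlet solutions. Suppose that there is $\hat p\in H^1(\Omega)$ such that $\hat\zeta:=f-\nabla\hat p$ is bounded, takes its values in $\mathcal Z$, and satisfies
\[
\int_\Omega\K(\hat\zeta)\cdot\nabla\theta\dd x=0\qquad\forall\,\theta\in C^\infty(\overline\Omega).
\]
Then $\nabla p_0=\nabla\hat p$, and $u_\eps\wto\K(\hat\zeta)$ without extraction.
\end{enumerate}
\end{theoremA}

Here $\mathrm d\mu/\mathrm dx$ is the density of the absolutely continuous part of $\mu$. Part (iii) is local: it holds whatever the flow does elsewhere. Part (iv) extends the validity of \eqref{cell}--\eqref{twopressure} from small data to the energy-stable range, without any smoothness of the limit.

The second theorem shows that the inclusion in \eqref{law} cannot be replaced by the cell law, or by any other single-valued law.

\begin{theoremB}
Let $N=3$, $L_0\in\mathbb N$ and $R\ge1$. There exist a solid $T$, which is a finite union of disjoint congruent spheroids, and a vector $\zeta_*\neq0$ with the following properties.
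\begin{enumerate}
\item For $|\zeta|\le R|\zeta_*|$, problem \eqref{cell} has exactly one solution. On this ball $\K$ is smooth and $\|\nabla\K-I\|\le\frac12$ in operator norm. In particular, $\K$ is strongly monotone there.
\item For $\zeta=\zeta_*$ and every integer $1\le L\le L_0$, the only $L\Z^3$-periodic solution of the equations in \eqref{cell} is $w_{\zeta_*}$.
\item For $\zeta=\zeta_*$ and some integer $L_*$, these equations have an $L_*\Z^3$-periodic solution $(w_*,q_*)$ whose mean velocity $U_*$ satisfies
\[
\zeta_*\cdot U_*<\zeta_*\cdot\K(\zeta_*),\qquad |U_*|\le2|\zeta_*| .
\]
\end{enumerate}
\end{theoremB}

To see the consequence, take the constant force $f_\eps=\zeta_*$ on the unit torus, with $1/\eps\in L_*\mathbb N$. By (i), system \eqref{cell}--\eqref{twopressure} has exactly one solution with $|f-\nabla p_0|\le R|\zeta_*|$, namely $\nabla p_0=0$ and $U=\K(\zeta_*)$. But $u_\eps=w_*(x/\eps)$ and $p_\eps=\eps q_*(x/\eps)$ solve \eqref{Peps}, and
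\[
p_\eps\to0,\qquad u_\eps\wto U_*\ne\K(\zeta_*).
\]
By (ii), no computation of steady flows on supercells of side at most $L_0$ would detect this limit. Corollary~\ref{cor:dirichlet} gives a version for Dirichlet solutions with forces $f_\eps\to f$.

There are two obstacles to Theorem~A. First, the convective force is bounded only in $L^1$, so the limit pressure could a priori jump. We rule this out by applying Hopf's extension \cite{Hopf} to the drag on each grain. Second, the energy flux between cells is cubic in the velocity and is not controlled by the dissipation. We estimate it on well-chosen surfaces, where Sobolev's inequality gains a dimension, a device used in \cite{BCD,BS}. For $N=3$ this is an endpoint case and gives a bound but no smallness. Smallness is obtained by assembling one surface from many small ones. The count resembles the one which excludes irrigation of Lebesgue measure at the critical exponent of branched transport \cite{DS}. Our measures on flow patterns are in the spirit of \cite{AM} and of the homogeneous statistical solutions of \cite{VF}.

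For Theorem~B we use Brinkman's limit \cite{Allaire91,HMS} to build an anisotropic friction whose axis rotates from layer to layer. A fast stream through this friction produces a sinusoidal transverse force, and hence a Kolmogorov flow. Marchioro's energy--enstrophy argument \cite{Marchioro} gives uniqueness in the cell. The instability of Meshalkin--Sinai \cite{MS} and Yudovich \cite{Yudovich} gives the second solution.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} contains the estimates in one cell. Section~\ref{sec:hom} passes to the limit. Section~\ref{sec:law} studies $\KK$ and proves Theorem~A. Section~\ref{sec:failure} proves Theorem~B and closes with the questions left open.

\section{Functional setting and cell estimates}\label{sec:prelim}

\subsection{Pore variables}

We omit the index $\eps$ and write
\[
u(y)=u_\eps(\eps y),\qquad P(y)=\eps^{-1}p_\eps(\eps y),\qquad g(y)=f_\eps(\eps y),
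\]
with $u$ and $g$ extended by zero outside $\eps^{-1}\Omega$. Then
\begin{equation}\label{pore}
-\Delta u+\diver(u\otimes u)+\nabla P=g\qquad\text{in }\F\cap\eps^{-1}\Omega .
\end{equation}
Let $Y_k=k+Y$, $\widehat Y_k=k+3Y$ and $I_\eps=\{k\in\Z^N:\eps(k+4Y)\subset\Omega\}$. Two indices $k,l$ are \emph{neighbours} if $|k-l|_\infty\le1$. For $k\in I_\eps$, let $P_k$ be the mean of $P$ over $k+Y^*$, and put
\[
a_k:=1+\int_{\widehat Y_k}\big(|\nabla u|^2+|g|^2\big)\dd y .
\]
Assumption~\ref{ass:energy} gives $\eps^N\sum_{k\in I_\eps}a_k\le C$. Since $u$ vanishes in the holes, $\|u\|_{L^4(\widehat Y_k)}\le Ca_k^{1/2}$. By \eqref{pore}, the norm of $\nabla P$ in $H^{-1}(\widehat Y_k\cap\F)$ is therefore at most $Ca_k$. Ne\v cas' inequality on this connected Lipschitz set yields
\begin{equation}\label{cellpressure}
\|P-P_k\|_{L^2(\widehat Y_k\cap\F)}\le Ca_k,\qquad |P_k-P_l|\le Ca_k\quad\text{for neighbours }k,l .
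\end{equation}

Let $\rho\ge0$ be a mollification of $\mathbf 1_Y$ at a scale smaller than $\operatorname{dist}(T,\partial Y)$. Then $\rho\in C_c^\infty(2Y)$ and $\sum_k\rho(\cdot-k)=1$. Moreover, $\rho=1$ near $\overline T$ and $\rho=0$ near all other holes. We shall also use the fact that a compactly supported solenoidal field has integral zero.

\subsection{A sublinear bound for the drag}

For $k\in I_\eps$, define $F_k\in\R^N$ by
\begin{equation}\label{Fk}
F_k\cdot\xi:=\int_{Y_k}\big[(u\otimes u-\nabla u):\nabla\phi^\xi(y-k)+g\cdot\phi^\xi(y-k)\big]\dd y .
\end{equation}
This does not depend on the choice of $\phi^\xi$, because the difference of two choices is a solenoidal test field for \eqref{pore}. Let $\Psi(t):=t\log(1+t)$, an increasing convex function.

\begin{lemma}\label{lem:drag}
We have $\Psi(|F_k|)\le C\int_{Y_k}(|\nabla u|^2+|g|^2)\dd y$. In the same way, $\Psi(|F|)\le CD$ on $\mathcal S$.
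\end{lemma}

\begin{proof}
Take $k=0$ and $|\xi|=1$, and denote the integral by $E$. The function $d=\operatorname{dist}(\cdot,T)$ is smooth, with bounded derivatives, on $\{0<d<d_0\}\Subset Y$ for some $d_0>0$. Let $\vartheta:\R\to[0,1]$ be smooth, with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. For $0<\delta\le1$, put $\chi=\vartheta(\delta\log(d_0/d))$, with $\chi=1$ on $\overline T$, and
\[
\phi:=\frac1{N-1}\diver\big[\chi\,(\xi\otimes y-y\otimes\xi)\big].
\]
This field is solenoidal, belongs to $C_c^\infty(Y)^N$ and equals $\xi$ near $\overline T$. It satisfies $|\phi|\le C\delta/d$ in $Y^*$ and $|\phi|+|\nabla\phi|\le Ce^{4/\delta}$. By Hardy's inequality,
\[
\Big|\int_Yu\otimes u:\nabla\phi\Big|=\Big|\int_{Y^*}(u\cdot\nabla u)\cdot\phi\Big|\le C\delta E .
\]
Hence $|F_0|\le C\delta E+Ce^{4/\delta}E^{1/2}$. If $E\le e^{16}$, take $\delta=1$ and use $\Psi(t)\le t^2$. Otherwise take $\delta=16/\log E$, which gives $|F_0|\le CE/\log E$.
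\end{proof}

\section{Homogenization: pressure, local energy, and statistical limit}\label{sec:hom}

Assumptions~\ref{ass:geometry} and~\ref{ass:energy} hold in this section. We extract a subsequence along which the limits $U$, $u_0$ and $\mu$ exist. Clearly $\diver U=0$.

\subsection{Compactness of the pressure}

Let $\bar p_\eps=\eps P_k$ and $F_\eps=F_k$ on $\eps Y_k$ for $k\in I_\eps$, and let both functions vanish elsewhere.

\begin{proposition}\label{prop:pressure}
After extraction, and after adding constants to $p_\eps$, there is $p_0\in W^{1,1}(\Omega)$ such that $\bar p_\eps\to p_0$ and $\mathbf 1_{\Omega_\eps}(p_\eps-p_0)\to0$ in $L^1_{\rm loc}(\Omega)$. Moreover, $F_\eps\wto f-\nabla p_0$ in $L^1(\Omega)^N$.
\end{proposition}

\begin{proof}
By \eqref{cellpressure}, the total variation of $\bar p_\eps$ on any $\Omega'\Subset\Omega$ is at most $C\eps^N\sum a_k\le C$ for small $\eps$. Likewise $\|p_\eps-\bar p_\eps\|_{L^1(\Omega'\cap\Omega_\eps)}\le C\eps$. Normalize $\bar p_\eps$ to have mean zero on a fixed ball. Compactness in $BV$ then gives both convergences, with some $p_0\in BV_{\rm loc}(\Omega)$. By Lemma~\ref{lem:drag}, $(F_\eps)$ is equi-integrable, so we may assume that $F_\eps\wto\zeta$ in $L^1(\Omega)^N$.

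Let $\theta\in C_c^\infty(\Omega)^N$ and $\Theta(y)=\sum_k\theta(\eps k)\rho(y-k)$. The field $\Theta-\sum_k\phi^{\theta(\eps k)}(\cdot-k)$ vanishes near the holes. Testing \eqref{pore} with it gives
\[
\sum_kF_k\cdot\theta(\eps k)=\int g\cdot\Theta\dd y+\int_\F P\diver\Theta\dd y-\int(\nabla u-u\otimes u):\nabla\Theta\dd y .
\]
Multiply by $\eps^N$. The last term becomes $O(\eps)$, since $|\nabla\Theta|\le C\eps$. The functions $\Theta(x/\eps)$ converge to $\theta$ weakly-$*$ in $W^{1,\infty}$, and their gradients vanish in the holes. Hence
\[
\int_\Omega\zeta\cdot\theta\dd x=\int_\Omega(f\cdot\theta+p_0\diver\theta)\dd x .
\]
Thus $\nabla p_0=f-\zeta\in L^1(\Omega)^N$, and $p_0\in W^{1,1}(\Omega)$ because $\Omega$ is Lipschitz.
\end{proof}

\subsection{The local energy identity}

The product $\nabla p_0\cdot U$ pairs an $L^1$ field with an $L^2$ field. It nevertheless gives the correct dissipation at almost every point.

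\begin{theorem}\label{thm:localenergy}
We have $\mathrm d\mu/\mathrm dx=(f-\nabla p_0)\cdot U$ almost everywhere in $\Omega$.
\end{theorem}

\begin{proof}
Almost every $x_0\in\Omega$ has the following properties \cite[Sections~1.6, 1.7 and~6.1]{EG}. It is an $L^2$-Lebesgue point of $f$ and $U$. The function $p_0$ is differentiable at $x_0$ in the $L^1$ sense. With $m_0=(\mathrm d\mu/\mathrm dx)(x_0)$, we have $|\mu-m_0\dd x|(B_r(x_0))=o(r^N)$. Fix such a point.

Subtract the tangent affine function of $p_0$ at $x_0$ from $p_\eps$, and subtract its gradient from $f_\eps$. This preserves \eqref{Peps}. We may thus assume that
\begin{equation}\label{flat}
\int_{B_r(x_0)}|p_0|\dd x=o(r^{N+1}),
\end{equation}
and we must prove $m_0=f(x_0)\cdot U(x_0)$. The measures $\eps^N\sum a_k\delta_{\eps k}$ converge weakly-$*$ in $\Omega$ to $\nu:=\mathrm dx+3^N(\mu+|f|^2\dd x)$. For some number $\nu_0$,
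\begin{equation}\label{nuflat}
|\nu-\nu_0\dd x|(B_r(x_0))=o(r^N).
\end{equation}

Fix an integer $n\ge1$. Let $Q=x_0+rY$, with $\mu(\partial Q)=0$, and divide $Q$ into $n^N$ cubes $Q_i$ of side $h=r/n$. We write $5Q_i$ for the concentric cube of side $5h$. We shall let $\eps\to0$, then $r\to0$, then $n\to\infty$. Constants may depend on $\nu_0$, but not on $\eps$, $r$ or $n$.

\emph{Step 1: good shells.} Put $b_k=a_k+(\eps/h)|P_k|$. By Proposition~\ref{prop:pressure},
\[
\limsup_{\eps\to0}\ \eps^N\!\!\sum_{\eps k\in5Q_i}b_k\le\nu(\overline{5Q_i})+\frac1h\int_{5Q_i}|p_0|\dd x .
\]
By \eqref{flat} and \eqref{nuflat}, the right-hand side is at most $Ch^N$ for all $i$, once $r$ is small depending on $n$. Let $\eps k_i$ be a point of $\eps\Z^N$ nearest to the centre of $Q_i$. The shells $\{k:|k-k_i|_\infty=t\}$, with integer $t\in[h/\eps,2h/\eps]$, are disjoint and lie in $\eps^{-1}(5Q_i)$. For small $\eps$, one of them, say $\Sigma_i$ with radius $t_i$, therefore satisfies
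\begin{equation}\label{goodshell}
\sum_{k\in\Sigma_i}b_k\le C(h/\eps)^{N-1}.
\end{equation}

\emph{Step 2: the energy flux through a good shell.} The shell $\Sigma_i$ is a union of $2N$ faces, each a discrete cube of dimension $N-1$. Regard $(P_k)$ as a piecewise constant function on a face. Apply the scaled embedding $BV\subset L^2$ if $N=3$, and $BV\subset L^\infty$ if $N=2$. By \eqref{cellpressure} we get
\[
\Big(\sum_{k\in\Sigma_i}P_k^2\Big)^{1/2}\le Ct_i^{(3-N)/2}\sum_{k\in\Sigma_i}\big(a_k+t_i^{-1}|P_k|\big)
\le Ct_i^{(3-N)/2}\sum_{k\in\Sigma_i}b_k .
\]
Use the Cauchy--Schwarz inequality, the bound $\sum a_k^{3/2}\le(\sum a_k)^{3/2}$ and \eqref{goodshell}. Since $(3-N)/2+3(N-1)/2=N$, this gives
\begin{equation}\label{shellflux}
\sum_{k\in\Sigma_i}\big(|P_k|a_k^{1/2}+a_k^{3/2}\big)\le Ct_i^{(3-N)/2}\Big(\sum_{k\in\Sigma_i}b_k\Big)^{3/2}\le C(h/\eps)^N .
\end{equation}

\emph{Step 3: assembling the shells.} Let
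\[
A=\bigcup_i\{k:|k-k_i|_\infty\le t_i\},\qquad \chi=\sum_{k\in A}\rho(\cdot-k).
\]
For small $\eps$, the function $\chi(x/\eps)$ equals $1$ on $Q$ and vanishes outside $Q^+:=x_0+(r+4h)Y$. Both $P$ and $u\otimes u$ are square integrable on the support of $\chi$, so we may test \eqref{pore} with $\chi u$. This gives
\begin{equation}\label{localbalance}
\int\chi\big(|\nabla u|^2-g\cdot u\big)\dd y
=\int_\F\Big[\big(P+\tfrac12|u|^2\big)u\cdot\nabla\chi-(\nabla u\,\nabla\chi)\cdot u\Big]\dd y .
\end{equation}

We have $|\nabla\chi|\le C$. The set $\{\nabla\chi\ne0\}$ is covered by those $\widehat Y_k$ for which $k\in A$ has a neighbour $l\notin A$. By \eqref{cellpressure}, each such cube contributes at most $C(|P_k|a_k^{1/2}+a_k^{3/2})$ to the right-hand side of \eqref{localbalance}. Such an index $k$ lies on some $\Sigma_i$, and then $\eps l\in5Q_i\setminus Q$. Only $Cn^{N-1}$ of the cubes $5Q_i$ are not contained in $Q$. By \eqref{shellflux}, the right-hand side of \eqref{localbalance}, multiplied by $\eps^N$, is therefore bounded in absolute value by $Cn^{N-1}h^N=Cr^N/n$.

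On the left-hand side, Poincar\'e's inequality in the cells shows that $Q^+\setminus Q$ contributes at most $C\nu(\overline{Q^+\setminus Q})$ in the limit. By \eqref{nuflat}, this too is at most $Cr^N/n$ for small $r$. Letting $\eps\to0$, we find
\[
\Big|\mu(Q)-\int_Qf\cdot U\dd x\Big|\le\frac Cn\,r^N .
\]
Divide by $r^N$, and let $r\to0$ and then $n\to\infty$.
\end{proof}

\subsection{The statistical limit}

We next record the flow patterns seen near each macroscopic point.

\begin{proposition}\label{prop:young}
For almost every $x\in\Omega$ there is a statistical cell solution $\PP_x$ with driving force $f(x)-\nabla p_0(x)$, mean flux $U(x)$ and barycentre $u_0(x,\cdot)$.
\end{proposition}

\begin{proof}
Write $u^k=u(k+\cdot)$ and consider the measures $\eps^N\sum_{k\in I_\eps}\delta_{(\eps k,u^k)}$ on $\overline\Omega\times\mathcal X$. Fix a ball $B$. The indices with $\eps(k+B)\not\subset\Omega$ have total weight tending to zero. Over the remaining indices, $\eps^N\sum\|u^k\|_{H^1(B)}^2\le C_B$. Since $H^1(B)$ embeds compactly in $L^4(B)$, the measures are tight. A subsequence converges narrowly, and the limit disintegrates as $\mathrm dx\otimes\PP_x$. We write $\E_x$ for the expectation under $\PP_x$.

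For $\theta\in C_c(\Omega)$, $G\in C_b(\mathcal X)$ and $l\in\Z^N$, a shift of the index shows that
\[
\eps^N\sum_k\theta(\eps k)\big[G(u^{k+l})-G(u^k)\big]\to0 .
\]
Hence $\PP_x$ is invariant for almost every $x$. The Dirichlet integral over a bounded open set is lower semicontinuous on $\mathcal X$, and the other constraints defining admissibility are closed. So $\PP_x$ is carried by admissible fields, and
\begin{equation}\label{lsc}
\E_xD\le\frac{\mathrm d\mu}{\mathrm dx}(x)\qquad\text{for a.e. }x .
\end{equation}

If $v\in C_c^\infty(\R^N)^N$ is solenoidal, then
\begin{equation}\label{forcevanishes}
\eps^N\sum_k\Big|\int g(k+y)\cdot v(y)\dd y\Big|\to0 .
\end{equation}
Indeed, this expression is bounded by $C_v\|f_\eps\|_{L^1}$. It is $O(\eps)$ when $f_\eps$ is replaced by a fixed function in $C_c^1$, because $\int v=0$. Density gives \eqref{forcevanishes}.

For $v$ supported in $\F$, the functional $G_v(z)=\int(z\cdot\Delta v+z\otimes z:\nabla v)$ is continuous on $\mathcal X$. By \eqref{pore} and \eqref{forcevanishes}, it vanishes almost everywhere for the limit measure. Taking a countable dense set of fields $v$, we obtain $\PP_x(\mathcal S)=1$.

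The functionals $J$ and $F$ are continuous on $\mathcal X$. The values $J(u^k)$ are bounded in mean square. The values $F_k$ are equi-integrable by Lemma~\ref{lem:drag}, and $F_k-F(u^k)$ tends to zero in mean by \eqref{forcevanishes}. We may therefore pass to the limit in both. Proposition~\ref{prop:pressure} gives $\E_xJ=U(x)$ and $\E_xF=f(x)-\nabla p_0(x)$. Replacing $J$ by $z\mapsto\int_Yz\cdot\varphi$, with $\varphi$ continuous and periodic, identifies the barycentre. Finally, \eqref{lsc} and Theorem~\ref{thm:localenergy} give $\E_xD\le\E_xF\cdot\E_xJ$.
\end{proof}

\section{The effective filtration law}\label{sec:law}

\subsection{Relative energy}

A statistical solution can be compared with any energy-stable cell flow.

\begin{lemma}\label{lem:relative}
Let $\PP$ be a statistical cell solution with driving force $\zeta$ and mean flux $V$. Let $w$ be an energy-stable solution of \eqref{cell}, with force $\zeta'$, flux $V'$ and constant $\gamma$. Then
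\begin{equation}\label{relative}
\gamma\,\E\int_Y|\nabla(u-w)|^2\dd y\le(\zeta-\zeta')\cdot(V-V').
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the averaged equation.} The matrix field $\mathsf T=\E(\nabla u-u\otimes u)$ is periodic and locally square integrable. Its divergence in $\F$ is a gradient $\nabla P$. Since $\F$ is connected and $\nabla P$ is periodic, $P$ is the sum of a periodic function and a linear function $-\zeta''\cdot y$. Thus $\int_Y\mathsf T:\nabla v=\zeta''\cdot J(v)$ for all periodic admissible $v$. The choice $v=\xi-\phi^\xi$ shows that $\zeta''=\E F=\zeta$.

Put $\bar u=\E u$ and $z=u-w$. Take $v=w$ above, and test \eqref{cell} with $\bar u$. This gives
\[
\int_Y\nabla\bar u:\nabla w=\zeta\cdot V'+\E\int_Yu\otimes u:\nabla w
=\zeta'\cdot V+\int_Yw\otimes w:\nabla\bar u .
\]
Integration by parts shows that the two convective terms add up to $\E\int_Yz\otimes z:\nabla w$. Since $D(w)=\zeta'\cdot V'$ and $\E D\le\zeta\cdot V$, we obtain
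\[
\E\int_Y\big(|\nabla z|^2+z\otimes z:\nabla w\big)\le(\zeta-\zeta')\cdot(V-V').
\]
It remains to prove that $\E\int_Y\mathcal Q(z)\ge0$, where $\mathcal Q(z)=(1-\gamma)|\nabla z|^2+z\otimes z:\nabla w$.

\emph{Step 2: approximation by fields of compact support.} By ergodic decomposition we may assume that $\PP$ is ergodic. Put $Z=\E J(z)$. Fix a realization $z$ which is generic for the multiparameter ergodic theorem, and let $z_\eps=z(\cdot/\eps)$. Then $z_\eps\wto Z$ in $L^2_{\rm loc}$.

Choose a unit vector $n\perp Z$ and a function $\psi\in C_c^\infty(B_1)$. Set $\theta=n\cdot\nabla\psi$ and $b=(Z\cdot\nabla\psi)n$, so that $\diver b=Z\cdot\nabla\theta$. Let $\mathfrak B_O:L^2_0(O)\to H^1_0(O)^N$ denote Bogovskii's right inverse of the divergence \cite{Galdi}, and put
\[
b_\eps=b+\mathfrak B_{B_1}\big((z_\eps-Z)\cdot\nabla\theta\big).
\]
These fields are bounded in $H^1$ and converge to $b$ in $L^2$. Their divergence equals $\diver(\theta z_\eps)$, which vanishes in the holes.

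We now apply Tartar's restriction \cite{Tartar}. Fix $\chi\in C_c^\infty(Y)$ equal to $1$ near $\overline T$. In each cell, written in pore variables, replace $b_\eps$ by $(1-\chi)b_\eps+\mathfrak B_{Y^*}\diver(\chi b_\eps)$. This is possible because $\int_{Y^*}\diver(\chi b_\eps)=-\int_T\diver b_\eps=0$. The new field $\tilde b_\eps$ has the same divergence and vanishes in the holes. It satisfies
\[
\|\tilde b_\eps\|_{L^2}+\eps\|\nabla\tilde b_\eps\|_{L^2}\le C\big(\|b_\eps\|_{L^2}+\eps\|\nabla b_\eps\|_{L^2}\big)\longrightarrow C\|b\|_{L^2}.
\]

Apply Definition~\ref{def:stable} to $y\mapsto(\theta z_\eps-\tilde b_\eps)(\eps y)$ and let $\eps\to0$. Since $\nabla w$ is bounded, the ergodic theorem gives
\[
0\le\|\theta\|_{L^2}^2\,\E\int_Y\mathcal Q(z)+C\|b\|_{L^2}\big(\|\theta\|_{L^2}+\|b\|_{L^2}\big),
\]
with $C$ independent of $\psi$. Finally take $\psi=j^{-1}\psi_0(x)\sin(j\,n\cdot x)$, with $\psi_0\ne0$, and let $j\to\infty$. Then $\|b\|_{L^2}\to0$, while $\|\theta\|_{L^2}^2\to\frac12\|\psi_0\|_{L^2}^2$.
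\end{proof}

\subsection{Proof of Theorem A}

The convergences and part (i) follow from Proposition~\ref{prop:pressure}, Theorem~\ref{thm:localenergy} and Proposition~\ref{prop:young}.

For (ii), let $w$ solve \eqref{cell}. Testing with $\xi-\phi^\xi$ and with $w$ gives $F(w)=\zeta$ and $D(w)=\zeta\cdot J(w)$. So $\delta_w$ is a statistical cell solution, and $\KK(\zeta)\ne\emptyset$. For fixed $\zeta$ the conditions in Definition~\ref{def:stat} are linear in $\PP$, which gives convexity. By Poincar\'e's inequality and Lemma~\ref{lem:drag},
\begin{equation}\label{JFD}
|J|^2+\Psi(|F|)\le CD\qquad\text{on }\mathcal S .
\end{equation}
Jensen's inequality now gives the bound in (ii), and also $\E D\le C|\zeta|^2$. Statistical cell solutions with bounded driving forces are therefore tight. As in Proposition~\ref{prop:young}, their limits are invariant and carried by $\mathcal S$. Along such a sequence $\E J$ and $\E F$ converge by \eqref{JFD}, and $\E D$ is lower semicontinuous. Hence the graph of $\KK$ is closed and its values are compact.

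For (iii), every solution of \eqref{cell} satisfies $\|\nabla w\|_{L^2(Y)}\le C|\zeta|$. H\"older's and Sobolev's inequalities in each cell give $|\int v\otimes v:\nabla w|\le C|\zeta|\int|\nabla v|^2$. Thus all small $\zeta$ belong to $\mathcal Z$. If $\zeta\in\mathcal Z$ and $w$ is the stable solution, Lemma~\ref{lem:relative} with $\zeta'=\zeta$ shows that every statistical cell solution equals $\delta_w$. The assertion about $u_0$ then follows from Proposition~\ref{prop:young}.

For (iv), put $\zeta=f-\nabla p_0$ and $\hat U=\K(\hat\zeta)$. By (ii), $\K$ is continuous on $\mathcal Z$ and $\hat U$ is bounded. By \eqref{law} and \eqref{energy},
\[
\int_\Omega\zeta\cdot U\dd x\le\mu(\Omega)\le\int_\Omega f\cdot U\dd x .
\]
Since $u_\eps\in H^1_0(\Omega)^N$ is solenoidal, $\int U\cdot\nabla\hat p=0$. Since $C^\infty(\overline\Omega)$ is dense in $W^{1,1}(\Omega)$, we also have $\int\hat U\cdot\nabla p_0=\int\hat U\cdot\nabla\hat p=0$. Therefore
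\[
\int_\Omega(\zeta-\hat\zeta)\cdot(U-\hat U)\dd x=\int_\Omega(\zeta-f)\cdot U\dd x\le0 .
\]
Lemma~\ref{lem:relative} now forces $\PP_x=\delta_{w_{\hat\zeta(x)}}$ for almost every $x$. Taking the mean drag and the mean flux gives $\zeta=\hat\zeta$ and $U=\hat U$, for every convergent subsequence. \qed

\subsection{When is there a monotone filtration law?}

The ergodic solutions cannot be omitted from the definition of $\KK$. Let $\mathcal G$ be the set of pairs $(\E F,\E J)$ coming from ergodic invariant probability measures on $\mathcal S$ with $\E D<\infty$. No energy inequality is assumed here.

\begin{corollary}\label{cor:criterion}
Each such measure satisfies $\E D=\E F\cdot\E J$. Each pair in $\mathcal G$ is the limit $(f-\nabla p_0,U)$ of a sequence satisfying Assumption~\ref{ass:energy}. If $\mathcal A:\R^N\to\R^N$ is continuous and monotone, then the law $U=\mathcal A(f-\nabla p_0)$ holds for all limits in Theorem~A if and only if $\mathcal G$ is contained in the graph of $\mathcal A$.
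\end{corollary}

\begin{proof}
For a generic realization $u$, the fields $u(\cdot/\eps)$ satisfy Assumption~\ref{ass:energy} with $f_\eps=0$. The ergodic theorem and Proposition~\ref{prop:pressure} give $U=\E J$, $-\nabla p_0=\E F$ and $\mu=\E D\dd x$. Together with Theorem~\ref{thm:localenergy}, this proves the first two assertions and the ``only if'' part of the third.

Conversely, suppose that $\mathcal G$ lies in the graph of $\mathcal A$, and let $V\in\KK(\zeta)$. Decompose the corresponding measure into ergodic components, with pairs $(\zeta',V')\in\mathcal G$. These pairs average to $(\zeta,V)$, and $\zeta'\cdot V'$ averages to $\E D\le\zeta\cdot V$. For each $\xi\in\R^N$, averaging the inequality $(\zeta'-\xi)\cdot(V'-\mathcal A(\xi))\ge0$ therefore gives $(\zeta-\xi)\cdot(V-\mathcal A(\xi))\ge0$. Minty's argument yields $V=\mathcal A(\zeta)$.
\end{proof}

\section{Failure of the cell problem}\label{sec:failure}

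From now on $N=3$. We work on tori $\R^3/\Lambda$, where $\Lambda\subset\Z^3$ has finite index. A bar denotes the mean over the torus. The \emph{spectrum} of a field is the set of frequencies $k$ in its expansion in the functions $e^{2\pi ik\cdot y}$. All velocities and velocity perturbations are solenoidal.

\subsection{The dispersion function}

The instability is encoded in a three-term recurrence, which is that of \cite{MS} with friction and drift added. For $\omega=(\lambda,\beta)\in[0,\infty)\times\R$ and $j\in\Z$, put
\[
t=\frac{\pi\lambda}{4(1+4\pi^2)},\qquad r_j=j^2+\frac14,\qquad c_j=\frac{r_j}{r_j-1}\big(1+4\pi^2r_j+i\pi\beta\big).
\]
Then $\operatorname{Re}c_0<0$, and $\operatorname{Re}c_j>1$ for $j\ne0$. Consider
\begin{equation}\label{recurrence}
c_jx_j=t(x_{j-1}-x_{j+1})\qquad(j\ne0),\qquad x\in\ell^2(\Z).
\end{equation}
Solutions decay faster than any power of $j$. If $x_0=0$, multiply by $\overline{x_j}$, sum, and take real parts; this gives $x=0$. Since $|c_j|\to\infty$, the Fredholm alternative gives a unique solution with $x_0=1$, and it depends continuously on $\omega$. For this solution we define
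\[
H(\omega):=1-t(x_{-1}-x_1)/c_0 .
\]

\begin{lemma}\label{lem:H}
There are $0<\lambda_0<\lambda_1$ such that $H$ does not vanish on the boundary of $\mathcal R:=(\lambda_0,\lambda_1)\times(-1,1)$ and has winding number $\pm1$ along it.
\end{lemma}

\begin{proof}
The residual $c_jx_j-t(x_{j-1}-x_{j+1})$ equals $c_0H$ for $j=0$ and vanishes otherwise. Multiply it by $\overline{x_j}$, conjugate the result when $j$ is odd, and sum over $j$. The terms containing $t$ cancel in pairs. With $c_j^\sharp=c_j$ for even $j$ and $c_j^\sharp=\overline{c_j}$ for odd $j$, we obtain
\[
H=1-\frac{W}{-c_0},\qquad W:=\sum_{j\ne0}c_j^\sharp|x_j|^2 .
\]
If $t>0$, then $W\ne0$, by \eqref{recurrence} with $j=1$. If also $\beta\ne0$, then
\[
|\arg W|\le|\arg c_1|<|\arg(-c_0)|<\pi/2 .
\]
Hence $\operatorname{Im}H$ is nonzero and has the sign of $\beta$.

For $\beta=0$, the function $H$ is real, and $H=1$ at $t=0$. Suppose that $W$ stayed bounded along a sequence $t\to\infty$. A subsequence of the solutions would converge pointwise to some $x\in\ell^2$ with $x_0=1$ and $x_{j-1}=x_{j+1}$ for all odd $j$, which is impossible. Thus $H(\lambda,0)\to-\infty$. Any $0<\lambda_0<\lambda_1$ with $H(\lambda_0,0)>0>H(\lambda_1,0)$ will do.
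\end{proof}

\subsection{A twisted array of spheroids}

Choose an even integer $\ell\ge2$ such that $m:=\ell^2+1\ge L_0\sqrt{\lambda_1}$, and set
\[
\tau=\frac1m(2\ell,0,1-\ell^2),\qquad \mathbf e=\frac1m(\ell^2-1,0,2\ell),\qquad y_\tau=y\cdot\tau .
\]
The frame $(\tau,e_2,\mathbf e)$ is orthonormal. Since $m\tau$ is a primitive integer vector,
\begin{equation}\label{lattice}
\Z^3\cap\mathbf e^\perp=\Z m\tau+\Z e_2,\qquad \{l\cdot\tau:l\in\Z^3\}=m^{-1}\Z .
\end{equation}
For $0\le\eta<\frac12$, define
\[
a(y)=\sin(\pi y_2)\,\tau+\cos(\pi y_2)\,\mathbf e,\qquad A=a\otimes a,\qquad M_\eta=I+\eta A .
\]
The matrix $A$ is $\Z^3$-periodic, with spectrum $\{0,\pm e_2\}$. Our intermediate model is the Brinkman system
\begin{equation}\label{brinkman}
-\Delta u+u\cdot\nabla u+M_\eta u+\nabla q=\zeta .
\end{equation}
Let $S_{\eta,\zeta}:H^{-1}\to H^1$ be the solution operator of $-\Delta v+\zeta\cdot\nabla v+M_\eta v+\nabla q=G$. Its norm is bounded uniformly in $\eta$ and $\zeta$, and $S_{\eta,\zeta}-S_{0,\zeta}=O(\eta)$ in operator norm.

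We recall some classical facts about a smooth convex body $B$ \cite{Galdi,HB}. For $\xi\in\R^3$, let $(V,q)$ be the exterior Stokes flow which equals $\xi$ on $B$ and vanishes at infinity. Then $|V|\le C|\xi||y|^{-1}$ and $|\nabla V|+|q|\le C|\xi||y|^{-2}$. The resistance matrix $\mathsf R$ of $B$ is characterized by
\begin{equation}\label{resistance}
\int_{\R^3\setminus B}\nabla v:(\nabla V-qI)\dd y=\xi'\cdot\mathsf R\xi
\end{equation}
for all compactly supported $H^1$ fields $v$, solenoidal or not, which equal a constant $\xi'$ on $B$. For an oblate spheroid with axis $a$, one has $\mathsf R=\mathsf R_\perp I+(\mathsf R_\parallel-\mathsf R_\perp)a\otimes a$. The ratio $\mathsf R_\parallel/\mathsf R_\perp$ varies continuously from $1$ for the ball to $3/2$ for the disc, and $\mathsf R$ scales linearly under dilation. So for each $\eta\in(0,\frac12)$ there is a spheroid with $\mathsf R=I+\eta\,a\otimes a$.

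Fix such an $\eta$. Divide $Y$ into cubes $C_j$ of side $h=1/n$, with centres $y^j$. Let $B_j$ be the above spheroid, centred at the origin and with axis $a(y^j)$, and put
\[
T_n:=\bigcup_j\,(y^j+h^3B_j).
\]
For large $n$ this solid satisfies Assumption~\ref{ass:geometry}. Let $S^n:H^{-1}\to H^1$ be the solution operator of the Stokes problem on $\R^3/\Lambda$ with $v=0$ on $T_n+\Z^3$. The next lemma is a form of Brinkman's limit \cite{Allaire91,HMS}. We include the proof for this geometry.

\begin{lemma}\label{lem:brinkman}
Fields vanishing on $T_n+\Z^3$ satisfy $\|v\|_{L^2}\le C\|\nabla v\|_{L^2}$, with $C$ independent of $n$. If $G_n\to G$ in $H^{-1}$, then $S^nG_n\to S_{\eta,0}G$ weakly in $H^1$ and strongly in $L^4$.
\end{lemma}

\begin{proof}
Let $j$ run over all the small cubes of the torus, and let $v^j$ be the mean of $v$ on $C_j$. We have $\|v-v^j\|_{L^6(C_j)}\le C\|\nabla v\|_{L^2(C_j)}$. Restricting the left-hand side to the hole gives $h^{3/2}|v^j|\le C\|\nabla v\|_{L^2(C_j)}$, and the first assertion follows. Hence $v_n=S^nG_n$ is bounded in $H^1$. Let $v$ be a weak limit.

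Fix a smooth solenoidal field $\varphi$. Let $(V_j,q_j)$ be the Stokes flow outside $y^j+h^3B_j$ with value $\varphi(y^j)$ on that body. For $|y-y^j|\ge h/8$, we have $|V_j|\le Ch^2$ and $|\nabla V_j|+|q_j|\le Ch$. Multiply $V_j$ and $q_j$ by a cut-off between the radii $h/4$ and $h/2$, and correct the divergence by Bogovskii's operator in that annulus. This gives $(\tilde V_j,\tilde q_j)$, with $\tilde V_j$ solenoidal. The stress $\mathsf T_j=\nabla\tilde V_j-\tilde q_jI$ has $L^2$ norm at most $Ch^{5/2}$ on $\{|y-y^j|\ge h/8\}$.

The same truncation at the scale $h^3$ gives a solenoidal field $\varphi_j$ which equals $\varphi-\varphi(y^j)$ on the hole and satisfies $\|\nabla\varphi_j\|_{L^2}\le Ch^{9/2}$. The field $\varphi^n=\varphi-\sum_j(\tilde V_j+\varphi_j)$ vanishes on the holes. It converges to $\varphi$ weakly in $H^1$, because $\|\nabla\tilde V_j\|_{L^2}^2\le Ch^3$ and $\|\tilde V_j\|_{L^2}\le Ch\|\nabla\tilde V_j\|_{L^2}$.

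Let $\chi_j$ be a cut-off between the radii $h/8$ and $h/4$. Split $v_n-v_n^j$ into its multiples by $\chi_j$ and by $1-\chi_j$. Apply \eqref{resistance} to the first part and Poincar\'e's inequality to the second. Integrating over the fluid, we find
\[
\int\nabla v_n:\nabla\tilde V_j=\int\nabla(v_n-v_n^j):\mathsf T_j
=-h^3v_n^j\cdot M_\eta(y^j)\varphi(y^j)+O\big(h^{5/2}\|\nabla v_n\|_{L^2(C_j)}\big).
\]
The errors sum to $O(h)$. The identity $\int\nabla v_n:\nabla\varphi^n=\langle G_n,\varphi^n\rangle$ thus tends to $\int(\nabla v:\nabla\varphi+M_\eta v\cdot\varphi)=\langle G,\varphi\rangle$.
\end{proof}

\subsection{Uniqueness on the cell and on small supercells}

We say that \eqref{brinkman} has \emph{property $\mathrm U(L,\zeta)$} if the following holds on $\R^3/L\Z^3$. Whenever $u$ and $u'$ are solutions with force $\zeta$, and $(z,\sigma)\in H^1\times\R^3$ is a nonzero solution of
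\begin{equation}\label{linearized}
-\Delta z+u\cdot\nabla z+z\cdot\nabla u'+M_\eta z+\nabla q=\sigma,
\end{equation}
we have $|\bar z-\sigma|<\frac12|\sigma|$. For a perforated medium we use the same definition, with admissible fields and without the term $M_\eta z$. Taking $(z,\sigma)=(u-u',0)$ shows that this property implies uniqueness.

For $\omega=(\lambda,\beta)\in\overline{\mathcal R}$, put
\[
\zeta_{\eta,\omega}:=\frac\lambda\eta\,\mathbf e+\beta\tau,\qquad v_\lambda:=-\lambda(1-\Delta)^{-1}A\mathbf e .
\]
The field $v_\lambda$ depends only on $y_2$ and is orthogonal to $e_2$. It satisfies
\begin{equation}\label{kolmogorov}
v_\lambda\cdot\tau=-\frac{2t}\pi\sin(2\pi y_2),\qquad |\partial_2v_\lambda|\le\lambda_1 .
\end{equation}

\begin{proposition}\label{prop:unique}
If $\eta>0$ is small enough, then \eqref{brinkman} has property $\mathrm U(L,\zeta)$ in both of the following cases:
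\begin{enumerate}[label=\textup{(\alph*)}]
\item $L=1$ and $|\zeta|\le R(\lambda_1+1)/\eta$;
\item $L\le L_0$ and $\zeta=\zeta_{\eta,\omega}$ with $\omega\in\overline{\mathcal R}$.
\end{enumerate}
For each such $\eta$, the medium $T_n$ has the same properties for all large $n$.
\end{proposition}

\begin{proof}
\emph{Step 1: the limit of fast advection.} Suppose that the first assertion fails along a sequence $\eta_i\to0$. We may assume that the case and the value of $L$ are fixed. Denote the data by $\zeta_i,u_i,u_i',z_i,\sigma_i$, and assume that $\eta_i\zeta_i\to\xi$. The field $v_i=u_i-\zeta_i$ solves
\[
-\Delta v_i+(\zeta_i+v_i)\cdot\nabla v_i+M_{\eta_i}v_i+\nabla q=-\eta_iA\zeta_i ,
\]
so it is bounded in $H^1$. The same holds for $v_i'=u_i'-\zeta_i$. The mean of \eqref{linearized} gives $\frac12|\sigma_i|\le|\bar z_i-\sigma_i|=\eta_i|\overline{Az_i}|$. Hence $z_i\ne0$, and after the normalization $\|z_i\|_{L^4}=1$ we have $\sigma_i\to0$. Testing \eqref{linearized} with $z_i$ bounds $z_i$ in $H^1$. We may assume that $v_i,v_i',z_i$ converge in $L^4$ to $v,v',z$, where $z\ne0$.

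After a diagonal extraction, $\zeta_i\cdot k$ converges in $[-\infty,\infty]$ for each $k\in L^{-1}\Z^3$. The frequencies with a finite limit form a subgroup $\Gamma\subset\xi^\perp$. On $\Gamma$ the limit is additive, so it equals $b\cdot k$ for some $b\in\R^3$. The operator $S_{0,\zeta_i}$ is the Leray projection followed by the multiplier $(1+4\pi^2|k|^2+2\pi\sqrt{-1}\,\zeta_i\cdot k)^{-1}$. Passing to the limit in each Fourier coefficient, we find that $v,v',z$ have spectrum in $\Gamma$. So do their products, and therefore
\begin{align}
v-\Delta v+(b+v)\cdot\nabla v+\nabla q&=g,\label{limitv}\\
z-\Delta z+(b+v)\cdot\nabla z+z\cdot\nabla v'+\nabla q'&=0 .\label{limitz}
\end{align}
Here $g$ is the part of $-A\xi$ with spectrum in $\Gamma$, and $v'$ also solves \eqref{limitv}. All three fields are smooth. Moreover, $\bar v=\bar v'=\bar g$ and $\bar z=0$. We show that $z=0$, which is a contradiction.

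\emph{Step 2: case (a).} If $g$ is constant, the energy identity for $v'-g$ gives $v'=g$. The energy identity for \eqref{limitz} then gives $z=0$.

Otherwise $\xi\ne0$, and all the fields are invariant in the direction $\xi$. The part of $v-\bar g$ orthogonal to $\xi$ has the form $\nabla^\perp\psi$, where $\nabla^\perp=|\xi|^{-1}\xi\times\nabla$ and $\bar\psi=0$. Put $\mathsf D=\Delta+4\pi^2$ and $b'=b+\bar g$. Taking the curl of \eqref{limitv} gives
\[
(1-\Delta+b'\cdot\nabla)\Delta\psi+\nabla^\perp\psi\cdot\nabla\mathsf D\psi=|\xi|^{-1}\xi\cdot\curl g .
\]
The right-hand side has spectrum in $\{\pm e_2\}$, so it is annihilated by $\mathsf D$. Testing with $\mathsf D\psi$ yields
\[
\sum_{k\in\Z^3\setminus\{0\}}(1+4\pi^2|k|^2)\,|k|^2\,(|k|^2-1)\,|\hat\psi_k|^2=0 .
\]
Hence $\mathsf D\psi=0$. The equation for $\psi$ is then linear and has a unique solution, so $v$ and $v'$ have the same stream function.

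By \eqref{limitz} and $\Delta\psi=-4\pi^2\psi$, the stream function $\varphi$ of $z$ solves
\begin{equation}\label{streamlin}
(1-\Delta+b'\cdot\nabla)\Delta\varphi+\nabla^\perp\psi\cdot\nabla\mathsf D\varphi=0 .
\end{equation}
Testing with $\mathsf D\varphi$ gives $\mathsf D\varphi=0$, and then $\varphi=0$. Thus $z$ is parallel to $\xi$, and $z\cdot\nabla v'=0$. The energy identity for \eqref{limitz} now gives $z=0$.

\emph{Step 3: case (b).} Here $\xi=\lambda\mathbf e$ with $\lambda\ge\lambda_0$, and $\Gamma=L^{-1}\Z^3\cap\mathbf e^\perp$. We may take $b=\beta\tau$, and then $v_\lambda$ solves \eqref{limitv}. Let $Z=v'-v_\lambda$, and let $Z^\sharp$ be the part of $Z$ with $k\cdot\tau\ne0$. By \eqref{lattice}, these frequencies satisfy $|k|\ge m/L$. Since $Z$ is solenoidal with mean zero, $Z\cdot e_2=Z^\sharp\cdot e_2$. The energy identity and \eqref{kolmogorov} give
\[
\int\big(|Z|^2+|\nabla Z|^2\big)=-\int(Z^\sharp\cdot e_2)\,\partial_2v_\lambda\cdot Z^\sharp\le\lambda_1\Big(\frac L{2\pi m}\Big)^2\int|\nabla Z|^2 .
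\]
By the choice of $m$, this forces $Z=0$. Hence $v'=v_\lambda$, and the same computation applied to \eqref{limitz} gives $z=0$.

\emph{Step 4: the perforated medium.} Fix $\eta$ as above. The forces in (a) and (b) range over compact sets. Suppose that the property fails for infinitely many $T_n$, with data $\zeta_n,u_n,u_n',z_n,\sigma_n$ normalized by $\|z_n\|_{L^4}+|\sigma_n|=1$. The energy identity and Lemma~\ref{lem:brinkman} bound $u_n$ and $u_n'$ in $H^1$. We have
\[
u_n=S^n\big(\zeta_n-\diver(u_n\otimes u_n)\big),\qquad z_n=S^n\big(\sigma_n-\diver(z_n\otimes u_n+u_n'\otimes z_n)\big),
\]
so $z_n$ is bounded in $H^1$ too. By Lemma~\ref{lem:brinkman}, a subsequence converges in $L^4$ to solutions of \eqref{brinkman} and \eqref{linearized}. The limit satisfies $(z,\sigma)\ne0$ and $|\bar z-\sigma|\ge\frac12|\sigma|$, which contradicts the first assertion.
\end{proof}

\subsection{A second steady flow}

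Let $\Lambda_*=\{l\in\Z^3:l\cdot\tau\in2\Z\}$. This lattice contains $2m\Z^3$. By \eqref{lattice}, the functions on $\R^3/\Lambda_*$ which are invariant along $\mathbf e$ are exactly the functions of $(y_\tau,y_2)$ with periods $2$ and $1$. Let $\Pi$ be the Fourier projection onto them.

Let $X$ be the space of real solenoidal $L^4$ fields on $\R^3/\Lambda_*$. Let
\[
X_0=\{\operatorname{Re}(c\,e^{i\pi y_\tau})\,e_2:c\in\mathbb C\},
\]
which we identify with $\mathbb C$, and let $X_1$ be its $L^2$-orthogonal complement in $X$. Put $z_0=\cos(\pi y_\tau)e_2$, which corresponds to $c=1$. We prescribe the $X_0$-component of the flow and treat the two parameters $\omega$ of the force as unknowns.

\begin{proposition}\label{prop:second}
There are $s,\varrho>0$ with the following property. For all small $\eta>0$, and all $n$ large depending on $\eta$, there exist $\omega=(\lambda,\beta)\in\mathcal R$ and $z\in X_1$ with $\|z\|_{L^4}<\varrho$ such that
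\[
u=\zeta_{\eta,\omega}+v_\lambda+s(z_0+z)
\]
is a $\Lambda_*$-periodic solution of the equations in \eqref{cell}, with $T=T_n$ and $\zeta=\zeta_{\eta,\omega}$.
\end{proposition}

\begin{proof}
We use the following stability property of the Leray--Schauder degree. Let $K_i$ and $K$ be continuous maps on the closure of a bounded open set $\mathcal O$, with ranges in a common compact set. Assume that $K_i(x_i)\to K(x)$ whenever $x_i\to x$, and that $K$ has no fixed point on $\partial\mathcal O$. By compactness, the straight homotopy from $K$ to $K_i$ has no fixed point on $\partial\mathcal O$ for large $i$. So $I-K_i$ and $I-K$ have the same degree.

\emph{Step 1: the limit problem and its linearization.} For $v,Z\in X$, set
\[
\mathcal T_0(v,\omega)=S_{0,\beta\tau}\Pi\big(-\lambda A\mathbf e-\diver(v\otimes v)\big),\qquad
\mathcal L_\omega Z=-S_{0,\beta\tau}\Pi\diver(v_\lambda\otimes Z+Z\otimes v_\lambda).
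\]
Then $\mathcal T_0(v_\lambda,\omega)=v_\lambda$, and the compact operator $\mathcal L_\omega$ is the derivative of $\mathcal T_0(\cdot,\omega)$ at this point.

Suppose that $(I-\mathcal L_\omega)Z\in X_0$. Then $Z$ is smooth, is invariant along $\mathbf e$ and has mean zero. Expand the stream function of its part orthogonal to $\mathbf e$ as
\[
\sum\varphi_{\alpha,j}\,e^{2\pi i(\alpha y_\tau+jy_2)},\qquad \alpha\in\tfrac12\Z,\quad j\in\Z,\quad(\alpha,j)\ne(0,0).
\]
Put $r=\alpha^2+j^2$ and $d_{\alpha,j}=(r-1)\varphi_{\alpha,j}$. By the computation leading to \eqref{streamlin}, and by \eqref{kolmogorov}, the stream function of $\mathcal L_\omega Z$ has coefficients
\[
\frac{2\alpha t\,(d_{\alpha,j-1}-d_{\alpha,j+1})}{r\,(1+4\pi^2r+2\pi i\alpha\beta)} .
\]
They equal $\varphi_{\alpha,j}$ unless $(\alpha,j)=(\pm\frac12,0)$.

For $\alpha=0$ this gives $\varphi_{0,j}=0$. For $|\alpha|\ge1$, clear the denominator, multiply by $\overline{d_{\alpha,j}}$, sum over $j$ and take real parts. We obtain $\sum_jr(1+4\pi^2r)(r-1)|\varphi_{\alpha,j}|^2=0$. Hence all $d_{\alpha,j}$ vanish, and then so do all $\varphi_{\alpha,j}$. For $\alpha=\frac12$, the sequence $(d_{1/2,j})$ solves \eqref{recurrence}, so it equals $d_{1/2,0}\,x$. The case $\alpha=-\frac12$ is the complex conjugate.

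The number $d_{1/2,0}$ is a fixed nonzero multiple of the $X_0$-component $c$ of $Z$. Consequently
\begin{equation}\label{schur}
(I-\mathcal L_\omega)Z=H(\omega)\,c\in X_0 .
\end{equation}
If $c=0$, then $Z$ is parallel to $\mathbf e$ and solves $Z-\Delta Z+(\beta\tau+v_\lambda)\cdot\nabla Z=0$. Hence $Z=0$.

Let $N_\omega:X_1\to X_1$ be the restriction of $I-\mathcal L_\omega$ followed by the projection onto $X_1$. We have just shown that $N_\omega$ is injective, so it is invertible. There is therefore a unique $z(\omega)\in X_1$, continuous in $\omega$, with $(I-\mathcal L_\omega)(z_0+z(\omega))\in X_0$. By \eqref{schur},
\begin{equation}\label{linearmap}
(I-\mathcal L_\omega)(z_0+z)=H(\omega)+(I-\mathcal L_\omega)\big(z-z(\omega)\big)\qquad(z\in X_1).
\end{equation}

\emph{Step 2: the degree of the limit problem.} Fix $\varrho>\max_{\overline{\mathcal R}}\|z(\omega)\|_{L^4}$, and let
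\[
\mathcal O=\{z\in X_1:\|z\|_{L^4}<\varrho\}\times\mathcal R .
\]
Identify $X=X_1\oplus X_0$ with $X_1\times\R^2$. Then \eqref{linearmap}, as a function of $(z,\omega)$, is a compact perturbation of the identity on $\overline{\mathcal O}$.

Deform the $X_0$-component of its last term linearly to zero. This gives the map $(N_\omega(z-z(\omega)),H(\omega))$. Next, in the first component only, contract $\omega$ to a fixed point of $\mathcal R$. No zero meets $\partial\mathcal O$ during these homotopies. By the product formula and Lemma~\ref{lem:H}, the degree of \eqref{linearmap} on $\mathcal O$ is $\pm1$.

For a map $\mathcal T(v,\omega)$ and for $s>0$, define
\[
\Phi[\mathcal T](z,\omega):=s^{-1}\big(v-\mathcal T(v,\omega)\big),\qquad\text{where }v=v_\lambda+s(z_0+z).
\]
The map $\Phi[\mathcal T_0]$ differs from \eqref{linearmap} by $O(s)$, uniformly on $\overline{\mathcal O}$. We fix $s$ so small that it has no zero on $\partial\mathcal O$ and has degree $\pm1$.

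\emph{Step 3: the Brinkman system.} Write $\zeta=\zeta_{\eta,\omega}$. For $\theta\in[0,1]$, put
\[
\mathcal T_\eta^\theta(v,\omega)=S_{\eta,\theta\zeta}\big(-\eta A\zeta-(1-\theta)\,\zeta\cdot\nabla v-\diver(v\otimes v)\big).
\]
For every $\theta$, the equation $v=\mathcal T_\eta^\theta(v,\omega)$ says exactly that $u=\zeta+v$ solves \eqref{brinkman}.

As $\eta\to0$, we have $\eta\zeta\to\lambda\mathbf e$. Since $\lambda\ge\lambda_0$, we also have $|\zeta\cdot k|\to\infty$ when $k\cdot\mathbf e\ne0$, while $\zeta\cdot k=\beta\tau\cdot k$ otherwise. Hence $\mathcal T^1_{\eta_i}(v_i,\omega_i)\to\mathcal T_0(v,\omega)$ in $X$ whenever $\eta_i\to0$ and $(v_i,\omega_i)\to(v,\omega)$. These maps send bounded sets into a fixed bounded set of $H^1$. By stability, $\Phi[\mathcal T_\eta^1]$ has no zero on $\partial\mathcal O$ and has degree $\pm1$ for small $\eta$. The same holds for $\Phi[\mathcal T_\eta^0]$, because the zeros do not depend on $\theta$.

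\emph{Step 4: the perforated medium.} Fix such an $\eta$. With $u=\zeta+v$, we have
\[
\mathcal T_\eta^0(v,\omega)=S_{\eta,0}\big(\zeta-\diver(u\otimes u)\big)-\zeta .
\]
Define $\mathcal T^n$ by the same formula, with $S^n$ in place of $S_{\eta,0}$. By Lemma~\ref{lem:brinkman} and stability, $\Phi[\mathcal T^n]$ has degree $\pm1$ for large $n$. It therefore has a zero in $\mathcal O$. At that zero $u=S^n(\zeta-\diver(u\otimes u))$, which is the assertion.
\end{proof}

\subsection{Proof of Theorem B}

Fix $\eta$ so small that Propositions~\ref{prop:unique} and~\ref{prop:second} apply. For large $n$, let $u_n$ be the solution given by Proposition~\ref{prop:second}, and let $\zeta_n$ be its force. Then $0<|\zeta_n|\le(\lambda_1+1)/\eta$. We show that $T=T_n$, $\zeta_*=\zeta_n$, $w_*=u_n$ and $L_*=2m$ have the required properties for some large $n$.

Proposition~\ref{prop:unique} gives (ii) and the uniqueness in (i). With $u=u'$ and $\sigma=0$, it also shows that the linearization of \eqref{cell} is injective, and hence invertible. By the implicit function theorem, $\K$ is smooth on the ball in (i). Its derivative in the direction $\sigma$ is the mean $\bar z$ of the solution of the linearized problem. This gives $\|\nabla\K-I\|\le\frac12$.

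For (iii), let $w_n$ be the cell solution with force $\zeta_n$. By Lemma~\ref{lem:brinkman} we may assume that $\zeta_n\to\zeta$, and that $u_n\to u$ and $w_n\to w$ in $L^4$, where $u$ and $w$ solve \eqref{brinkman}.

The vector $\zeta$ is orthogonal to $e_2$, and $M_\eta(y_2)$ preserves $e_2^\perp$. Hence $S_{\eta,0}\zeta$ depends only on $y_2$ and is orthogonal to $e_2$. Its convective term vanishes, so it solves \eqref{brinkman}. By Proposition~\ref{prop:unique} it equals $w$. In particular, the $X_0$-component of $w$ is zero. That of $u$ is $s$, so $u\ne w$.

Let $\mathfrak a(v,v')$ be the mean of $\nabla v:\nabla v'+M_\eta v\cdot v'$ over $\R^3/\Lambda_*$. Then $\mathfrak a(w,v)=\zeta\cdot\bar v$ for all solenoidal $v$, and $\mathfrak a(u,u)=\zeta\cdot\bar u$. Therefore
\[
\zeta\cdot\bar w-\zeta\cdot\bar u=\mathfrak a(u-w,u-w)>0,\qquad |\bar u|\le|\zeta| .
\]
Both inequalities in (iii) follow for large $n$ in the subsequence. \qed

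\subsection{Bounded domains and remaining questions}

The failure is not caused by the periodic outer conditions.

\begin{corollary}\label{cor:dirichlet}
Take the medium of Theorem~B, with $R$ larger than a suitable absolute constant. In every $\Omega$ there are a piecewise constant force $f$ with $|f|\le R|\zeta_*|$, uniformly bounded forces $f_\eps$ equal to $f$ outside a set of measure $O(\eps)$, and Dirichlet solutions of \eqref{Peps}, such that $p_0=0$ and $U\ne\K(f)$ on a nonempty open set.
\end{corollary}

\begin{proof}
Interpolation on a fine regular triangulation gives a continuous, piecewise affine field $\mathsf A$ with compact support in $\Omega$, such that $\curl\mathsf A=U_*$ on one simplex and $|\curl\mathsf A|\le C_1|U_*|$. Here $C_1$ is an absolute constant. Let $\mathsf A_i$ be the affine pieces of $\mathsf A$, and put $U_i=\curl\mathsf A_i$.

We have $\K(0)=0$. By Theorem~B(i) and the contraction principle, the range of $\K$ contains the ball of radius $R|\zeta_*|/2$. So if $R\ge4C_1$, each $U_i$ is the flux of a cell solution $(w_i,q_i)$ with force $\zeta_i$. On the distinguished simplex we use $(w_*,q_*,\zeta_*)$ instead. Let $f=\zeta_i$ on the $i$-th piece.

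Write $w_i=U_i+\curl\mathsf B_i$, where $\mathsf B_i=(-\Delta)^{-1}\curl w_i$ is periodic and smooth in $\F$. Let $i(k)$ label a piece containing $\eps k$, and set
\[
u(y)=\curl\sum_k\rho(y-k)\big[\eps^{-1}\mathsf A_{i(k)}(\eps y)+\mathsf B_{i(k)}(y)\big],\qquad
P(y)=\sum_k\rho(y-k)\,q_{i(k)}(y).
\]
Near each hole, and at all points more than a few cells away from the interfaces, $(u,P)$ coincides with one of the pairs $(w_i,q_i)$. In the remaining region, the brackets belonging to neighbouring indices differ by a field which is bounded, together with its derivatives, independently of $\eps$. This holds because $\mathsf A$ is Lipschitz.

Thus $u$ is admissible and has compact support. The force defined by \eqref{pore} is uniformly bounded and equals $f(\eps y)$ away from the interfaces; in the holes we set it equal to $f(\eps y)$. Returning to the variable $x$, we obtain $p_\eps\to0$ and $u_\eps\wto\curl\mathsf A$. On the distinguished simplex, $U=U_*\ne\K(f)$.
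\end{proof}

We end with the limits of these results. Theorem~B is three-dimensional, and its proof gives no explicit lower bound for $|U_*-\K(\zeta_*)|$. The force is independent of $\eps$ on the torus, whereas in Corollary~\ref{cor:dirichlet} it only converges strongly. In Theorem~A we do not exclude a singular part of $\mu$. Every ergodic flux is attained by Corollary~\ref{cor:criterion}, but we do not know whether every point of $\KK(\zeta)$ is. Finally, Lemma~\ref{lem:drag} uses the no-slip condition, and the critical regime with wall slip or a non-Newtonian stress is not treated here.

\end{document}
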